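\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Hk}{\mathcal H}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Ek}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\overline{\rm Av}}
\newcommand{\dens}{\overline{\rm dens}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\HS}{{\rm HS}}

\begin{document}

\title[On the spectrum of parabolic product flows]{On the spectrum of parabolic product flows in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
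We show that the direct product of two typical translation flows of large genus has absolutely continuous spectrum on the tensor product of the mean-zero subspaces, although each factor has singular spectrum. This follows from an asymptotically sharp estimate: for almost every translation surface of genus $g$, the spectral measures of all mean-zero functions have Hausdorff dimension $1-o(1)$ as $g\to\infty$. The proof is based on an uncertainty principle for the vertical and horizontal flows.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Translation flows on surfaces of higher genus are a model case of parabolic dynamics, and their spectrum lies between the two classical extremes. They are never mixing \cite{Katok}. A typical one is rigid, by the argument of Veech \cite{Veech84}, so its spectrum is singular. A typical one is also weakly mixing \cite{AF}, so its spectrum is continuous. It remains to find how large the sets carrying the spectral measures are. This is a form of Sinai's question on the local asymptotics of these measures, recorded in \cite{BuSo3}.

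We begin with the notation. A \emph{translation surface} $X$ is a compact Riemann surface with a nonzero holomorphic one-form $dx+i\,dy$. Almost every such form in genus $g$ has $2g-2$ simple zeros. For $g\ge3$ let $\Hk_g$ be the corresponding (principal) stratum of surfaces of area one, with labelled zeros, and let $\mu_g$ be the Masur--Veech probability measure on it. This measure is $SL(2,\R)$-invariant, and it is mixing for the Teichm\"uller flow $a_\tau={\rm diag}(e^\tau,e^{-\tau})$. The vertical flow $h_t$ and the horizontal flow $u_x$ on $X$ preserve the area $\mm$. The vertical flow is a suspension over an interval exchange, with a piecewise constant roof given by the periods of the class
$$
\vec s=[dy]\in H^1(X,\R).
$$
The \emph{spectral measure} of $f\in L^2(X)$ is defined by
$$
\langle f\circ h_t,f\rangle=\int_\R e^{2\pi i\om t}\,d\sig_f(\om),\qquad t\in\R,
$$
and similarly for any measure-preserving flow. The mean-zero functions form the space $L^2_0(X)$. For a finite measure $\sig$ on $\R$ we write $\dim\sig\ge\beta$ if
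$$
\liminf_{r\to0}\frac{\log\sig([\om-r,\om+r])}{\log r}\ge\beta\quad\mbox{for $\sig$-a.e. }\om.
$$
Equivalently, $\sig$ vanishes on all sets of Hausdorff dimension less than $\beta$.

Bufetov and Solomyak proved H\"older bounds for the spectral measures of typical suspension flows over substitutions \cite{BuSo1}, and of typical translation flows in genus two \cite{BuSo3}. Arbitrary genus was treated by Forni \cite{Forni22} and in \cite{BuSo5}, and interval exchanges by Avila, Forni and Safaee \cite{AFS}. These results give $\dim\sig_f\ge\gam$ for some unspecified $\gam>0$. Local dimensions can also be expressed through Lyapunov exponents of the spectral cocycle \cite{BuSo4}. This determines them at Lebesgue-typical frequencies, see \cite{RS}, but such frequencies need not carry any spectral mass.

Estimates of this kind control the direct product $h_t\times H_t$ with another flow $(Y,H_t,\nu)$, because the spectral measure of $(f\otimes\varphi)(p,y)=f(p)\varphi(y)$ is $\sig_f*\sig_\varphi$. For substitution flows, a power saving in the time averages of the correlations of $f\otimes\varphi$ was obtained in \cite{BuSo2}. We show that in large genus the spectral type itself changes when one passes to the product.

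\begin{theorem}\label{th-prod}
For every $\gam\in(0,1)$ there is $g_0(\gam)$ with the following properties.

{\bf (i)} If $g,g'\ge g_0(1/2)$, then for almost every $(X,X')\in\Hk_g\times\Hk_{g'}$ the product of the vertical flows has purely absolutely continuous spectrum on $L_0^2(X)\otimes L_0^2(X')$.

{\bf (ii)} Let $g\ge g_0(\gam)$, and let $(Y,H_t,\nu)$ be a measure-preserving flow on a standard probability space. Then for almost every $X\in\Hk_g$ the spectral measure of $f\otimes\varphi$ is absolutely continuous for all $f\in L^2_0(X)$ and all $\varphi\in L^2(Y)$ with $\dim\sig_\varphi\ge\gam$.

{\bf (iii)} Let $g\ge g_0(\gam)$. For almost every $X\in\Hk_g$ there is a dense set of $f\in L_0^2(X)$ such that, for every flow $(Y,H_t,\nu)$ and every $\varphi\in L^2(Y)$,
$$
\Bigl\|\int_0^R(f\otimes\varphi)\circ(h_t\times H_t)\,dt\Bigr\|_2\le C_f\|\varphi\|_2\,R^{(1+\gam)/2},\qquad R>0.
$$
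\end{theorem}

In (i) and (ii) the correlations therefore tend to zero without any averaging in time. Part (ii) applies, for instance, when $H_t$ is one of the substitution flows of \cite{BuSo2}, or a typical translation flow of any fixed genus at least two. Theorem~\ref{th-prod} is a consequence of our main result.

\begin{theorem}\label{th-dim}
For every $\eps>0$ there is $g_1(\eps)$ such that for all $g\ge g_1(\eps)$ and $\mu_g$-almost every $X\in\Hk_g$,
$$
\dim\sig_f\ge1-\eps\quad\mbox{for all } f\in L_0^2(X).
$$
\end{theorem}

Thus the dimension of the spectrum tends to the largest possible value, whereas previously it was only known to be positive. Unlike the H\"older bounds quoted above, the theorem concerns $\sig_f$-almost every frequency. We do not claim the exponent $1-\eps$ uniformly in $\om$ for Lipschitz functions, and the functions in Theorem~\ref{th-prod}(iii) need not be Lipschitz. We have not computed $g_1(\eps)$, and we do not treat the other strata.

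\section{Proof of Theorem~\ref{th-prod} assuming Theorem~\ref{th-dim}}

Put $g_0(\gam)=g_1(\gam/2)$. We start with (ii). The functions $\varphi$ with $\dim\sig_\varphi\ge\gam$ form a closed invariant subspace. Let $\sig'$ be its maximal spectral type, and let $\sig$ be that of $L^2_0(X)$. For almost every $X$ the measure $\sig\times\sig'$ has lower local dimension at least $1+\gam/2$ almost everywhere. It is therefore a countable sum of compactly supported measures of finite $1$-energy. By the projection theorem \cite[Theorem 9.7]{Mattila}, its image under
$$
(\om,\om')\mapsto e^\tau\om+\om'
$$
is absolutely continuous for almost every $\tau$. (Compare \cite{DGS}, where convolutions of singular spectral measures are studied for Schr\"odinger operators.) The vertical flow of $a_\tau X$ is $h_{e^\tau t}$, so the conclusion of (ii) holds for $a_\tau X$ for almost every $\tau$. Since $\mu_g$ is $a_\tau$-invariant, (ii) follows from Fubini's theorem.

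Part (i) follows from (ii) and Theorem~\ref{th-dim} applied to $X'$.

For (iii), let $\Pi(\cdot)$ be the spectral projections of the vertical flow. Given $f\in L_0^2(X)$, let $F_n$ be the set of $\om$ such that $\sig_f([\om-r,\om+r])\le nr^{1-\gam}$ for all $r>0$. Then $f'=\Pi(F_n)f$ tends to $f$ as $n\to\infty$. The measure $\sig_{f'}*\sig_\varphi$ gives mass at most $n\|\varphi\|_2^2\,r^{1-\gam}$ to every interval of length $r$. Hence the integral of $(\pi\om)^{-2}\sin^2(\pi R\om)$ against it is $O(n\|\varphi\|_2^2R^{1+\gam})$, which is the required bound for $f'$. \qed

\bigskip

Here is the idea behind Theorem~\ref{th-dim}. Throughout the paper,
$$
N=4g-4
$$
is the number of vertical separatrices entering the zeros. Localize $f$ to a frequency window of width $1/T$. We will see that the result typically oscillates in the \emph{horizontal} direction at frequencies of order $NT$, and neither much faster nor much slower. Localizations to two nested windows of very different widths are then almost orthogonal, and this means that the smaller window has small relative mass.

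The horizontal frequencies are governed by the failure of the two flows to commute. Let
$$
Z_{t,x}=\{p\in X:\ h_tu_xp=u_xh_tp\}
$$
be the set of points at which the rectangular path with sides $t$ and $x$ closes up. Its area does not depend on the signs of $t$ and $x$, as one sees by starting from another corner. By $a_\tau$-invariance we can therefore define
$$
w_g(A)=\int_{\Hk_g}\mm(Z_{t,x})\,d\mu_g,\qquad\mbox{where } A=N|tx|.
$$

\begin{prop}\label{prop-close}
For every $A>0$ we have $w_g(A)\ge1-A$ and
$$
\limsup_{g\to\infty}w_g(A)\le\frac1{1+A}.
$$
\end{prop}

Bowen, Rafi and Vallejos \cite{BRV} have announced a description of the local limit of $\mu_g$ which would give $w_g(A)\to e^{-A}$. We do not rely on it, and we prove Proposition~\ref{prop-close} in Section~\ref{sec-close}. The link between $w_g$ and the spectrum is Proposition~\ref{prop-freq} below. The two propositions are combined in Section~\ref{sec-final}.

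\section{Random frequency windows and spectral measures}

Write $V_t\phi=\phi\circ h_t$ and $U_x\phi=\phi\circ u_x$, and let $Q$ be the self-adjoint operator with $U_x=e^{2\pi ixQ}$. Norms without a subscript are $L^2$ norms. Fix $L\ge2$ and put
$$
T_j=L^j,\qquad X_j=a_{j\log L}X,\qquad j\in\Z.
$$
The surfaces $X_j$ share the same points and the same area measure. The flows of $X_j$ are $h_{T_jt}$ and $u_{x/T_j}$. We write $\Av_j(c_j)=\limsup_n\frac1n\sum_{j\le n}c_j$, and $\dens$ denotes upper density.

Let $f\in L^2_0(X)$ be Lipschitz, with $\|f\|=1$, and let $\sig=\sig_f$. Choose a random frequency $\om$ with law $\sig$. Given $\om$, choose independent $y_1,y_2,\ldots$, with $y_j$ uniform in the interval of length $1/T_j$ centered at $\om$. Let $I_j$ be the interval of length $1/T_j$ centered at $y_j$. Set $J_0=\R$ and
$$
J_j=I_1\cap\dots\cap I_j,\qquad f_j=\sig(J_j)^{-1/2}\,\Pi(J_j)f .
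$$
Let $\Fk_j$ be the $\sigma$-algebra generated by $y_1,\ldots,y_j$. The conditional law of $\om$ given $\Fk_j$ is $\sig_{f_j}$, and
\begin{equation}\label{overlap}
\langle f_j,f_i\rangle=\bigl(\sig(J_j)/\sig(J_i)\bigr)^{1/2},\qquad i\le j.
\end{equation}
This is a repeated indirect measurement in the sense of \cite{BB}. We use it in the spirit of the local entropy averages of \cite{HoSh}.

\begin{lemma}\label{lem-dim}
If almost surely $\limsup_n\frac1n\log\sig(J_n)\le-\beta\log L$, then $\dim\sig\ge\beta$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, almost surely there is $c>0$ such that the distance from $\om$ to the endpoints of $I_j$ exceeds $cj^{-2}L^{-j}$ for all $j$. So $J_n$ contains the interval of radius $cn^{-2}L^{-n}$ around $\om$.
\end{proof}

Let $s_0,s_1,\ldots$ be auxiliary independent random variables with the Fej\'er density $(\pi s)^{-2}\sin^2(\pi s)$. Put
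$$
s^{(n)}=\sum_{k<n}L^{-k}s_k,\qquad s=\sum_{k\ge0}L^{-k}s_k,
$$
and denote averaging over these variables by $\E_s$. Since $s_0$ has a density, the law of $s^{(n)}$ converges to that of $s$ in total variation. For $0<\alpha<1$ we have
\begin{equation}\label{moments}
\E_s|s|^{\alpha}+\E_s|s|^{-\alpha}=O_\alpha(1),\quad\mbox{uniformly in } L\ge2,
\end{equation}
because $|s|^\alpha\le\sum_kL^{-k\alpha}|s_k|^\alpha$ and the density of $s$ is at most $1$.

\begin{lemma}\label{lem-av}
Let $i<j$ and $t=T_js^{(j-i)}$. For every bounded operator $B$,
\begin{equation}\label{dephase}
\E\bigl[\langle Bf_j,f_j\rangle\mid\Fk_i\bigr]=\E_s\langle BV_tf_i,V_tf_i\rangle.
\end{equation}
If $B$ is Hilbert--Schmidt, then
\begin{equation}\label{hs}
\bigl|\E[\langle Bf_j,f_j\rangle\mid\Fk_i]\bigr|\le\|B\|_\HS\ \E\bigl[\sig(J_j)/\sig(J_i)\mid\Fk_i\bigr]^{1/2}.
\end{equation}
In both statements $B$ may depend on $y_1,\ldots,y_i$.
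\end{lemma}

\begin{proof}
Let $T=T_j$, let $I(y)$ be the interval of length $1/T$ centered at $y$, and put $\Phi(y)=\Pi(I(y))f_{j-1}$. Given $\Fk_{j-1}$, the variable $y_j$ has density $T\|\Phi(y)\|^2$, and $f_j=\Phi(y_j)/\|\Phi(y_j)\|$. Therefore
$$
\E[\langle Bf_j,f_j\rangle\mid\Fk_{j-1}]=T\int\langle B\Phi(y),\Phi(y)\rangle\,dy .
$$
Since $\int e^{2\pi iyt}\Phi(y)\,dy=(\pi t)^{-1}\sin(\pi t/T)\,V_tf_{j-1}$, Plancherel's theorem gives (\ref{dephase}) for $i=j-1$. The general case follows by iteration.

The right side of (\ref{dephase}) equals ${\rm tr}(B\mathsf R)$, where $\mathsf R$ is the average of the orthogonal projections onto the vectors $V_tf_i$. The characteristic function $\chi(\xi)=\E_se^{2\pi i\xi t}$ is a product of tent functions, so $0\le\chi\le1$. Thus
$$
\|\mathsf R\|_\HS^2=\iint\chi(\xi-\xi')^2\,d\sig_{f_i}(\xi)\,d\sig_{f_i}(\xi')\le\iint\chi(\xi-\xi')\,d\sig_{f_i}(\xi)\,d\sig_{f_i}(\xi')=\langle\mathsf Rf_i,f_i\rangle.
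$$
By (\ref{dephase}), applied to the projection onto $f_i$, and by (\ref{overlap}), the last quantity is $\E[\sig(J_j)/\sig(J_i)\mid\Fk_i]$.
\end{proof}

We will use the strong law of large numbers for martingale differences in the following form. If the variables $c_j$ are uniformly bounded and $c_j$ is $\Fk_j$-measurable, then for every fixed $l$, almost surely
\begin{equation}\label{slln}
\frac1n\sum_{l<j\le n}\bigl(c_j-\E[c_j\mid\Fk_{j-l}]\bigr)\longrightarrow0 .
\end{equation}

Let $\tau_j$ be the rescaled horizontal spectral measure of $f_j$, that is, the probability measure with
$$
\widehat\tau_j(x):=\int e^{2\pi ix\xi}\,d\tau_j(\xi)=\langle U_{x/(NT_j)}f_j,f_j\rangle.
$$
Let $\theta$ be a continuous function bounded between two positive constants, and put $\Lambda=\theta(Q/(NT_{j-1}))$. Writing $\langle f_{j-1},f_j\rangle=\langle\Lambda^{1/2}f_{j-1},\Lambda^{-1/2}f_j\rangle$ and using (\ref{overlap}), we obtain the \emph{uncertainty inequality}
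\begin{equation}\label{uncert}
\frac{\sig(J_j)}{\sig(J_{j-1})}\le\int\theta(\xi)\,d\tau_{j-1}(\xi)\cdot\int\frac{d\tau_j(\xi)}{\theta(L\xi)}.
\end{equation}
So we need to know the measures $\tau_j$ on average. Put $\kappa_g=64/(g-2)$.

\begin{prop}\label{prop-freq}
There is an absolute constant $L_0$ such that the following holds for $L\ge L_0$ and $g\ge3$. For $\mu_g$-almost every $X$ and every $f$ as above, the sequence $\frac1n\sum_{j\le n}\tau_j$ is almost surely tight, and each of its limit points $\tau$ satisfies
\begin{equation}\label{freq}
\bigl|\widehat\tau(x)-\E_s\,w_g(|xs|)\bigr|\le\sqrt{\kappa_g}\quad\mbox{for all } x\in\R.
\end{equation}
\end{prop}

\section{Proof of Proposition~\ref{prop-freq}}

In this section $g$ is fixed. The surface $X$ is assumed to be generic in the sense of Birkhoff for countably many functions on $\Hk_g$, none of which depends on $f$.

\subsection{Preliminary considerations}
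We first show that $f_j$ is usually regular in the horizontal direction at the scale $1/T_j$. Define
$$
\Ek(\phi)=\int_0^\infty\|U_x\phi-\phi\|^2\,\frac{dx}{x^{3/2}}={\rm const}\cdot\bigl\||Q|^{1/4}\phi\bigr\|^2,\qquad e_j=T_j^{-1/2}\Ek(f_j).
$$
Then $e_0<\infty$, because $f$ is Lipschitz. By the spectral theorem,
\begin{equation}\label{reg}
\|U_{x/T_j}f_j-f_j\|^2\le C|x|^{1/2}e_j,\qquad\int|\xi|^{1/2}\,d\tau_j\le Ce_j .
\end{equation}

\begin{lemma}\label{lem-reg}
If $L\ge L_0$, then almost surely $\lim_{R\to\infty}\dens\{j:e_j>R\}=0$.
\end{lemma}

\begin{proof}
We use an inequality of Lasota--Yorke type. Let $\ell_X(t)$ be the least horizontal length of a saddle connection whose vertical length is at most $|t|$. The map $h_{-t}$ is undefined on $N$ vertical segments. They cut the horizontal leaves into intervals, on each of which $h_{-t}$ is a translation. Such an interval sweeps out a rectangle with a zero on each vertical side, so its length is at least $\ell_X(t)$.

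Let $d(p)$ be the distance from $p$ to the ends of its interval. For $x>0$, the point $p'=h_tu_xh_{-t}p$ equals $u_xp$ unless both $d(p)\le x$ and $d(p')\le x$. Hence
$$
\|U_xV_t\phi-V_t\phi\|^2=\int|\phi(p')-\phi(p)|^2\,d\mm\le\|U_x\phi-\phi\|^2+4\int_{\{d\le x\}}|\phi|^2\,d\mm,
$$
and so $\Ek(V_t\phi)\le\Ek(\phi)+8\int|\phi|^2d^{-1/2}\,d\mm$. On an interval of length $\ell$, the fractional Hardy inequality \cite[Ch.~1, Theorem 11.2]{LM} and scaling give
$$
\int|\phi|^2d^{-1/2}\le C\iint\frac{|\phi(a)-\phi(b)|^2}{|a-b|^{3/2}}\,da\,db+C\ell^{-1/2}\int|\phi|^2.
$$
Integrating over the intervals, we get, with an absolute constant $C_0\ge1$,
$$
\Ek(V_t\phi)\le C_0\,\Ek(\phi)+C_0\,\ell_X(t)^{-1/2}\|\phi\|^2.
$$
Take $L_0=4C_0^2$. Since $\ell_X(T_jt)=\ell_{X_j}(t)/T_j$, formula (\ref{dephase}) yields
$$
\E[e_j\mid\Fk_{j-1}]\le\tfrac12e_{j-1}+b(X_j),\qquad b(X):=C_0\,\E_s\,\ell_X(s_0)^{-1/2}.
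$$
By the Siegel--Veech formula \cite{Veech98}, $\mu_g\{\ell_X(t)\le\eps\}=O_g(\eps|t|)$. So $\int\ell_X(t)^{-1/2}d\mu_g=O_g(|t|^{1/2})$, and $b$ is integrable.

For $R>0$ the product
$$
\prod_{j=1}^n\frac{e_j+R}{\frac12e_{j-1}+b(X_j)+R}
$$
is a nonnegative supermartingale, hence it is almost surely bounded. By the inequality $1+v\le e^v$, it is at least
$$
\frac R{e_0+R}\,\exp\sum_{j=1}^n\Bigl(\frac{e_{j-1}}{2(e_{j-1}+R)}-\frac{b(X_j)}R\Bigr).
$$
Therefore $\Av_j\bigl(e_j/(e_j+R)\bigr)\le2R^{-1}\int b\,d\mu_g$, which proves the lemma.
\end{proof}

Together with (\ref{reg}), this gives the tightness claimed in Proposition~\ref{prop-freq}.

\subsection{A variant of the Erd\H{o}s--Kahane argument}
Next we show that $f_j$ is rarely close to an eigenfunction. Let $\|\cdot\|_j$ be the Hodge norm of $X_j$ on $H^1(X,\R)$, and let $\dist_j$ be the corresponding distance to the lattice $H^1(X,\Z)$. Recall that $\|v\|_j\le L^j\|v\|_0$ for $j\ge0$ \cite{Forni02}. The arguments of \cite{Forni22,BuSo5} keep $\om\vec s$ away from the lattice for a positive proportion of the time. We need a proportion close to one, and we get it from the large number of expanding directions.

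\begin{prop}\label{prop-EK}
For $\mu_g$-almost every $X$ and every $\om\ne0$,
\begin{equation}\label{EK}
\lim_{\eta\to0}\dens\{j\ge1:\ \dist_j(\om\vec s)\le\eta\}\le\kappa_g .
\end{equation}
\end{prop}

\begin{proof}
The Kontsevich--Zorich exponents $1=\lambda_1\ge\dots\ge\lambda_g$ of $\Hk_g$ have sum at least $(g-1)/4$ by \cite[Theorem 1]{EKZ}. For $k=\lceil g/8\rceil$ this sum is at most $g/8+g\lambda_k$. Hence $k\lambda_k\ge(g-2)/64=1/\kappa_g$.

We first fix a generic $X$, with its norms $\|\cdot\|_j$, and prove (\ref{EK}) with $\vec s$ replaced by Lebesgue-almost every $v\in H^1(X,\R)$. Take $\vartheta>\kappa_g$, $\delta>0$, and $\lambda<\lambda_k$ such that $k\lambda\vartheta>1$. Let $F$ be the sum of the Oseledets spaces with exponents at least $\lambda_k$, so that $\dim F\ge k$. By the theorems of Oseledets and Birkhoff, there are a constant $C_1$ and a set of \emph{regular times} $j$, of density greater than $1-\delta$, such that
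\begin{itemize}
\item $\|v\|_{j-l}\le C_1L^{-\lambda l}\|v\|_j$ for all $v\in F$ and $l\ge0$;
\item $\|v\|_j\ge1/C_1$ for all nonzero $v\in H^1(X,\Z)$.
\end{itemize}
Let $n$ be large and $\eta=L^{-\lambda n}$. Given a set $S$ of $q$ regular times at mutual distances at least $n$, consider
$$
\mathcal B_S=\{v\in H^1(X,\R)/H^1(X,\Z):\ \dist_j(v)\le2\eta\ \mbox{ for all } j\in S\}.
$$
We claim that its Haar measure is at most $(40C_1\eta)^{kq}$.

For each $j\in S$ choose a $10\eta$-separated set $\Xi_j$ of at least $(40C_1\eta)^{-k}$ points in the ball of radius $1/(4C_1)$ of $(F,\|\cdot\|_j)$. It is enough to show that the translates $\mathcal B_S+\sum_{j\in S}v_j$, where $v_j\in\Xi_j$, are pairwise disjoint. Take two different choices $(v_j)$ and $(v_j')$, and let $j$ be the first time at which they differ. Then $10\eta\le\|v_j-v_j'\|_j\le1/(2C_1)$, so $\dist_j(v_j-v'_j)\ge10\eta$. The later differences have total $\|\cdot\|_j$-norm at most $\frac12\sum_{l\ge1}\eta^l\le\eta$. So the difference of the two sums has $\dist_j\ge9\eta>4\eta$, and the claim follows.

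Now restrict $v$ to a bounded set and $\om$ to a compact subset of $\R\setminus\{0\}$. Call $v$ \emph{$M$-bad} if, for some such $\om$, there are at least $\vartheta M$ regular times $j\le M$ with $\dist_j(\om v)\le\eta$. These times contain a set $S$ as above with $q=\lceil\vartheta M/n\rceil$. Moreover, $\om'v\in\mathcal B_S$ for some $\om'$ in a fixed net of $O(L^M/\eta)$ frequencies. There are at most $(en/\vartheta)^q$ possible sets $S$. Hence the Lebesgue measure of the $M$-bad vectors is
$$
O(L^M/\eta)\cdot\bigl[(en/\vartheta)(40C_1)^kL^{-k\lambda n}\bigr]^q .
$$
Since $k\lambda\vartheta>1$, this decays exponentially in $M$ when $n$ is large. By the Borel--Cantelli lemma, for almost every $v$ the limit in (\ref{EK}) is at most $\vartheta+\delta$ for all $\om\ne0$. We let $\vartheta\to\kappa_g$ and $\delta\to0$.

To pass to $v=\vec s$, note that (\ref{EK}) is unchanged if $X$ is dilated, or if the norms $\|\cdot\|_j$, $j\ge1$, are replaced by uniformly equivalent ones. Drop the condition on the area, and take a small product chart in the period coordinates $([dx],[dy])$ on which all surfaces have a common triangulation. Two surfaces in the chart with the same $[dx]$ are related by a piecewise affine map preserving $dx$. This map stays uniformly quasiconformal under $a_\tau$ for $\tau\ge0$, so the Hodge norms along the two forward orbits are uniformly equivalent. Almost every slice $[dx]={\rm const}$ contains a generic surface, and then (\ref{EK}) holds for almost every surface in that slice. Fubini's theorem completes the proof.
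\end{proof}

The next lemma is a quantitative form of Veech's criterion \cite{Veech84}.

\begin{lemma}\label{lem-veech}
There is an almost everywhere finite measurable function $C(X)$ such that for all $\om\in\R$ and all unit vectors $\phi\in L^2(X)$,
$$
\dist_0(\om\vec s)\le C(X)\,\Delta,\qquad\Delta:=\sup_{|t|,|x|\le1}\bigl(\|V_t\phi-e^{2\pi i\om t}\phi\|+\|U_x\phi-\phi\|\bigr).
$$
\end{lemma}

\begin{proof}
Represent a class $c\in H_1(X,\Z)$ by a closed path made of horizontal and vertical segments and avoiding the zeros. The corresponding composition $W$ of flow maps is the identity on some open set $O$, and $\|\phi\circ W-e^{2\pi i\om\vec s(c)}\phi\|\le C\Delta$. Thus
$$
|1-e^{2\pi i\om\vec s(c)}|\cdot\|\phi\|_{L^2(O)}\le C\Delta.
$$
For almost every $X$ the vertical flow is minimal, so finitely many sets $h_{t_1}O,\ldots,h_{t_k}O$ cover $X$ up to a null set. This gives $1\le k\|\phi\|_{L^2(O)}+C\Delta$. The two inequalities imply $|1-e^{2\pi i\om\vec s(c)}|\le C'\Delta$, with $C'$ independent of $\phi$ and $\om$. Apply this to a basis of $H_1(X,\Z)$, and let $C(X)$ be the best constant.
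\end{proof}

\begin{lemma}\label{lem-atoms}
Almost surely, $\limsup_{n\to\infty}\Av_i\bigl(\sig(J_{i+n})/\sig(J_i)\bigr)\le\kappa_g$.
\end{lemma}

\begin{proof}
The flow is ergodic and $f$ has mean zero, so $\om\ne0$ almost surely. Fix $\delta\in(0,1)$. By Proposition~\ref{prop-EK} and Lemma~\ref{lem-reg}, there are $\eta,R>0$ such that for every $l$ the set
$$
G=\{m>l:\ \dist_m(\om\vec s)>\eta,\ \ C(X_m)\le R,\ \ e_{m-l}\le R\}
$$
has a complement of upper density at most $\kappa_g+\delta$. For $m\in G$ apply Lemma~\ref{lem-veech} to the surface $X_m$, the frequency $T_m\om$ and the vector $f_{m+l}$. Using (\ref{reg}) and $\om\in J_{m+l}$, we find
$$
\eta/R\le2\pi L^{-l}+CR^{1/2}L^{-l/4}+2\|f_{m+l}-f_{m-l}\|.
$$
Fix $l$ so large that the first two terms add up to less than $\eta/(2R)$. By (\ref{overlap}) there is then $c>0$ with $\sig(J_{m+l})\le(1-c)\,\sig(J_{m-l})$ for all $m\in G$.

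If $[i+l,i+n-l]$ contains at least $\delta n$ elements of $G$, then $\sig(J_{i+n})/\sig(J_i)\le(1-c)^{\delta n/(2l)}$. By double counting, the remaining $i$ have upper density at most $(\kappa_g+\delta)n/((1-\delta)n-2l)$. Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Rectangles which do not close up}
The commutator $W=W_{t,x}=u_{-x}h_{-t}u_xh_t$ preserves area, and its set of fixed points is $Z=Z_{t,x}$. We have
\begin{equation}\label{comm}
V_tU_xV_{-t}\phi=(U_x\phi)\circ W,\qquad\phi\circ W=\mm(Z)\,\phi+D\phi+B\phi,
\end{equation}
where
$$
D\phi=(1_Z-\mm(Z))\,\phi,\qquad B\phi=1_{X\setminus Z}\cdot(\phi\circ W).
$$
We show that, viewed at a much earlier time of the Teichm\"uller flow, $D$ is small and $B$ is a Hilbert--Schmidt operator of bounded norm. For $r>0$ define the smoothing operators
\begin{equation}\label{smooth}
K_i=\frac1{4r^2}\int_{-r}^r\int_{-r}^rV_{T_it'}U_{x'/T_i}\,dt'\,dx',\qquad i\in\Z.
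\end{equation}
Fix $x\in\R$ and a compactly supported continuous function $\psi:\Hk_g\to[0,1]$. With $D$ and $B$ built from $W_{s,x/N}$, put
$$
\alpha_l(X)=\psi(X_{-l})\,\E_s\|K_{-l}^*DK_{-l}\|_\HS^2,\qquad\beta_l(X)=\psi(X_{-l})\,\E_s\|K_{-l}^*BK_{-l}\|_\HS^2 .
$$

\begin{lemma}\label{lem-marked}
The functions $\alpha_l,\beta_l$ are uniformly bounded, and
$$
\lim_{M\to\infty}\frac1M\sum_{l\le M}\int\alpha_l\,d\mu_g=0,\qquad\limsup_{M\to\infty}\frac1M\sum_{l\le M}\int\beta_l\,d\mu_g\le1.
$$
\end{lemma}

\begin{proof}
The kernel of $K_0$ at $(p,q)$ is $(2r)^{-2}$ times the number of intersections of the vertical segment of length $2r$ centered at $p$ with the horizontal one centered at $q$. This number is bounded when $X$ lies in a compact set. It is locally constant in $(X,p,q)$, unless one of the segments meets a zero or an endpoint of the other. So the kernel $k_X(p,q)$ of $K_0K_0^*$ is bounded over compact sets and, by dominated convergence, continuous at almost every $(X,p,q)$. Also $\iint k_X\,d\mm\,d\mm=1$. Writing $k_l=k_{X_{-l}}$ and $a=1_Z-\mm(Z)$, we have
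\begin{align*}
\|K_{-l}^*DK_{-l}\|_\HS^2&=\iint a(p)\,a(q)\,k_l(p,q)^2\,d\mm(p)\,d\mm(q),\\
\|K_{-l}^*BK_{-l}\|_\HS^2&=\iint_{(X\setminus Z)^2}k_l(p,q)\,k_l(Wp,Wq)\,d\mm(p)\,d\mm(q).
\end{align*}

The Teichm\"uller flow is mixing on the strata with marked points. Hence for almost every $(X,p,q)$ the Ces\`aro means of $\psi(X_{-l})k_l(p,q)^2$ converge to a constant. Since $\int a\,d\mm=0$, the claim about $\alpha_l$ follows.

For $\beta_l$ we use two consequences of the work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}.
\begin{itemize}
\item If $X$ has a dense $SL(2,\R)$-orbit in a non-hyperelliptic component, then $X$ with any distinct regular points marked has a dense orbit in the corresponding marked stratum (Apisa \cite{Apisa}).
\item For every surface, possibly with marked points, the Teichm\"uller orbit of almost every rotation of the surface equidistributes in its orbit closure (Chaika and Eskin \cite[Theorem 1.1]{CE}).
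\end{itemize}
The second statement also holds in negative time, by rotating through $\pi/2$. When the orbit closure is a whole stratum, it holds along the times $-l\log L$ too. Indeed, the flow average of any limit of the discrete empirical measures is the Masur--Veech measure, and that measure is ergodic for $a_{\log L}$.

Let $\mathcal R(p)$ be the set of regular points joined to $p$ by a path of zero holonomy. It is countable, it is not affected by the action of $SL(2,\R)$, and it contains every point $W_{t,x}p$. For almost every $(p,q)$ the sets $\mathcal R(p)$ and $\mathcal R(q)$ are disjoint. We combine the two statements above with Fubini's theorem and the rotation invariance of $\mu_g$. It follows that for almost every $(X,p,q)$, and for \emph{all} $p'\in\mathcal R(p)\setminus\{p\}$ and $q'\in\mathcal R(q)\setminus\{q\}$, the sequence $(X_{-l},p,q,p',q')$ equidistributes in the stratum with four marked points. The Ces\`aro means of $\psi(X_{-l})k_l(p,q)k_l(p',q')$ then converge to $\int\psi\,d\mu_g\le1$. We conclude by dominated convergence.
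\end{proof}

\subsection{Proof of Proposition~\ref{prop-freq}}
Both terms in (\ref{freq}) are continuous for $x\ne0$, so it suffices to treat one rational $x$. Fix an integer $n\ge1$, a number $r>0$ and a function $\psi$ as above. Let $l>n$ satisfy $L^l\ge|x|/r$. For $j>l$ write
$$
i=j-l,\qquad m=i+n,\qquad\delta_m=\pi r+\sup_{|x'|\le r}\|U_{x'/T_i}f_m-f_m\|.
$$
By (\ref{reg}) and Lemma~\ref{lem-reg}, $\Av_m(\delta_m)\to0$ as $r\to0$ with $n$ fixed.

Apply (\ref{dephase}) between the times $m$ and $j$, and replace $s^{(l-n)}$ by $s$, whose law is symmetric. With (\ref{comm}) this gives
$$
\Bigl|\E[\widehat\tau_j(x)\mid\Fk_m]-\E_s\bigl(\mm(Z)+\langle Df_m,f_m\rangle+\langle Bf_m,f_m\rangle\bigr)\Bigr|\le\delta_m+o_l(1).
$$
Here $Z,D,B$ come from the commutator $W_{s,x/N}$ of the surface $X_j$, and $o_l(1)\to0$ as $l\to\infty$, uniformly in $j$. The main term $\E_s\,\mm(Z)$ is a function $\zeta(X_j)$ with $\int\zeta\,d\mu_g=\E_s\,w_g(|xs|)$.

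Let $K_i'$ be the operator (\ref{smooth}) with the factor $e^{-2\pi iy_iT_it'}$ inserted in the integral. The spectral measure of $f_m$ is carried by $I_i$, so
$$
\|K_i'f_m-f_m\|\le\delta_m,\qquad\bigl\|K_i|f_m|-|f_m|\bigr\|\le\delta_m .
$$
Since $\langle Df_m,f_m\rangle=\langle D|f_m|,|f_m|\rangle$, we get
$$
|\langle Df_m,f_m\rangle|\le\|K_i^*DK_i\|_\HS+2\delta_m .
$$
The kernel of $K_i'^*BK_i'$ is dominated in absolute value by that of $K_i^*BK_i$. Hence by (\ref{hs}),
$$
\bigl|\E[\langle Bf_m,f_m\rangle\mid\Fk_i]\bigr|\le\|K_i^*BK_i\|_\HS\ q_i^{1/2}+2\,\E[\delta_m\mid\Fk_i],\qquad q_i:=\E\Bigl[\frac{\sig(J_{i+n})}{\sig(J_i)}\Bigm|\Fk_i\Bigr].
$$
We use these bounds with weight $\psi(X_i)$, and the trivial bounds $\|D\|,\|B\|\le1$ with weight $1-\psi(X_i)$. The result is
\begin{multline*}
\bigl|\E[\widehat\tau_j(x)\mid\Fk_i]-\zeta(X_j)\bigr|\le\alpha_l(X_j)^{1/2}+\beta_l(X_j)^{1/2}q_i^{1/2}\\
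+2(1-\psi(X_i))+5\,\E[\delta_m\mid\Fk_i]+o_l(1).
\end{multline*}
Now average over $j$, using (\ref{slln}), Birkhoff's theorem and the Cauchy--Schwarz inequality. Almost surely, every limit point $\tau$ satisfies
\begin{multline*}
\bigl|\widehat\tau(x)-\E_s\,w_g(|xs|)\bigr|\le\Bigl(\int\alpha_l\,d\mu_g\Bigr)^{1/2}+\Bigl(\int\beta_l\,d\mu_g\Bigr)^{1/2}\,\Av_i\Bigl(\frac{\sig(J_{i+n})}{\sig(J_i)}\Bigr)^{1/2}\\
+2\int(1-\psi)\,d\mu_g+5\,\Av_m(\delta_m)+o_l(1).
\end{multline*}
The left side does not depend on $l,\psi,r,n$. Take the Ces\`aro limit in $l$, using Lemma~\ref{lem-marked} and the concavity of the square root. Then let $\psi\uparrow1$, next $r\to0$, and finally $n\to\infty$, each along a sequence. Lemma~\ref{lem-atoms} gives (\ref{freq}). \qed

\section{Proof of Proposition~\ref{prop-close}}\label{sec-close}

We use three known facts about $\Hk_g$ as $g\to\infty$.
\begin{itemize}
\item[(a)] The Masur--Veech volume of $\Hk_g$ is $(4+o(1))\,2^{-(2g-2)}$ \cite{Agg1}. In particular, the surfaces of area at most one have Lebesgue measure at least $C^{-g}$ in period coordinates.
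\item[(b)] For two distinct labelled zeros $P,P'$, the expected number of saddle connections from $P$ to $P'$ with holonomy in a set $\Omega\subset\R^2$ is $c_g\,{\rm area}(\Omega)$, where $c_g\to4$ \cite{Veech98,Agg2}.
\item[(c)] The largest distance from a point of $X$ to the set of zeros has expectation $O(\sqrt{\log g/g})$ \cite{MRR}.
\end{itemize}

\subsection{Short curves}
Call a simple closed curve \emph{$K$-short} if it consists of at most four straight segments, each of length at most $K/\sqrt g$ and with no zero in its interior. We compare volume with a count of maps, in the spirit of \cite{GPY,BL}.

\begin{lemma}\label{lem-short}
Fix $K,\delta>0$. The probability that $X\in\Hk_g$ contains at least $\delta g$ disjoint, non-contractible, pairwise non-homotopic $K$-short curves tends to zero as $g\to\infty$.
\end{lemma}

\begin{proof}
Put $\rho=g^{-1/2}\log g$. By (c) we may assume that every point is within distance $\rho$ of the set $\Sigma$ of zeros. Suppose $X$ contains $r=\lceil\delta g\rceil$ curves as in the statement. Let $S$ consist of the zeros and the corners of the curves. Extend the sides of the curves to a maximal family of straight segments of length at most $4\rho$, with endpoints in $S$, whose interiors avoid $S$ and each other. Let $G$ be the resulting graph with vertex set $S$. Extend $G$ to a triangulation $\mathcal T$ by straight segments, with the same vertices \cite{MS}. It has $O(g)$ edges.

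\smallskip
\emph{Step 1: $H_1(X,G)=0$.} This group is generated by the Delaunay edges of $S$, which have length at most $2\rho$. If it is nonzero, take a shortest arc with endpoints on $G$ representing a nonzero class. Its length is at most $2\rho$, and its interior avoids $G$, so it is straight.

If both endpoints are interior to edges, the arc is orthogonal to both edges, and we slide it along them until it meets a vertex. By minimality this happens at an endpoint. So we may assume that one endpoint is in $S$. Prolong the other end along its edge to the nearer vertex. The new path has length at most $4\rho$. Pulling it tight in the surface cut along $G$, we get a chain of segments of length at most $4\rho$, with endpoints in $S$, which do not cross $G$. By maximality they are edges of $G$. So the class is zero, a contradiction.

\smallskip
\emph{Step 2: the volume of one combinatorial type.} Fix the type of $(\mathcal T,G)$, with the zeros labelled, and let $d=4g-3=\dim H_1(X,\Sigma)$. By Step 1, the cycles of the graph $G/\Sigma$ generate $H_1(X,\Sigma)$. Choose $d$ independent ones among the fundamental cycles of a spanning tree. Their periods are coordinates with a nonzero integer Jacobian with respect to the period coordinates. They are obtained from the holonomies of the edges of $G$ by a totally unimodular matrix with $O(g)$ columns. The image of a cube of side $8\rho$ under such a matrix has volume at most $C^g(8\rho)^d$. So the possible periods fill a set of volume at most $C^g\rho^{2d}$ in $H^1(X,\Sigma;\C)$.

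The surfaces triangulated by $\mathcal T$ form a subset of $H^1(X,S;\C)$ defined by $O(g)$ strict quadratic inequalities, which say that the triangles have positive area. By Warren's bound \cite{Warren}, this subset meets each fiber of the linear map $H^1(X,S;\C)\to H^1(X,\Sigma;\C)$ in at most $C^g$ connected components. Along a component only the points of $S\setminus\Sigma$ move, and the surface stays the same. Hence our surfaces of the given type, together with their contractions to area less than one, have Lebesgue measure at most $C^g\rho^{2d}$.

\smallskip
\emph{Step 3: the number of types.} The Harer--Zagier recursion \cite{HZ} for the number $\epsilon_h(n)$ of rooted one-face maps of genus $h$ with $n$ edges is
$$
(n+1)\,\epsilon_h(n)=(4n-2)\,\epsilon_h(n-1)+(2n-1)(n-1)(2n-3)\,\epsilon_{h-1}(n-2).
$$
It gives $\epsilon_h(n)\le5^nn^{2h}$ by induction. Any map is obtained from a one-face map by adding non-crossing chords in its face. So there are at most $C^gg^{2h}$ maps of genus $h\le g$ with $O(g)$ edges.

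Our $r$ curves cut $X$ into $c_0$ planar pieces and $c_1$ pieces of positive genus. Each planar piece has at least three boundary circles, so $c_0\le2r/3$. Keep the $r-c_0-c_1+1$ curves outside a spanning tree of the adjacency graph of the pieces. In the interior of each piece of positive genus, add a non-separating cycle of the barycentric subdivision of $\mathcal T$. This produces at least $r'=\lceil r/3\rceil$ disjoint cycles whose union does not separate $X$.

Cut along $r'$ of them and cap the holes. We get a map of genus $g-r'$ with $O(g)$ edges. To recover $(\mathcal T,G)$, it suffices to mark some faces, edges and vertices, in $C^g$ ways, and to pair the holes, in at most $(2r')^{r'}$ ways. There are at most $(Cg)^{2g}$ ways to label the zeros. The number of types is therefore at most $C^gg^{4g-r'}$.

\smallskip
By (a), the probability in question is at most
$$
o(1)+C^gg^{4g-r'}\rho^{8g-6}\le o(1)+g^{-\delta g/3+o(g)}.\qedhere
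$$
\end{proof}

From now on fix $A>0$ and put $t=x=\sqrt{A/N}$. For $p\in Z_{t,x}$ let $\gam_p$ be the closed rectangular path at $p$.

\begin{lemma}\label{lem-loops}
The expected area of the set of $p\in Z_{t,x}$ for which $\gam_p$ is not contractible tends to zero as $g\to\infty$.
\end{lemma}

\begin{proof}
Suppose this set has area at least $\delta$. Each side of $\gam_p$ starts at the image of $p$ under an area-preserving map. So the points $p$ for which $\gam_p$ meets a given loop $\gam_{p'}$ have area at most $8tx$. Choosing greedily, we find at least $\delta N/(8A)$ disjoint non-contractible loops $\gam_p$.

If $\gam_p$ is simple, let $c_p=\gam_p$. Otherwise let $c_p$ be a simple closed proper subarc of $\gam_p$. Such a subarc has nonzero holonomy, so it is not contractible. All these curves are $\sqrt A$-short.

No three of them are homotopic. Otherwise one of the three, and with it the whole loop $\gam_p$ containing it, lies in the annulus bounded by the other two. If the core of the annulus has nonzero holonomy, then $\gam_p$, which has zero holonomy, is contractible. If the core has zero holonomy, then all three curves are whole rectangular loops. By Stokes' formula each of the three annuli between them then has area $|tx\pm tx|$, hence $2tx$. This is impossible, since one annulus is the union of the other two.

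By Lemma~\ref{lem-short}, the area is thus less than $\delta$ with probability tending to one.
\end{proof}

\subsection{Pairs of separatrices}
For a zero $P$, let $\Gam_P$ be the union of the two vertical segments of length $t$ that enter $P$. Almost surely these sets are disjoint. A \emph{bridge} from $P$ to $P'$ is a horizontal segment going to the right from $\Gam_P$ to $\Gam_{P'}$, whose interior avoids $\Gam_P\cup\Gam_{P'}$. We allow $P=P'$. Let $b_{PP'}(\ell)$ be the length of the set of points of $\Gam_P$ at which such a bridge of length at most $\ell$ starts. In the rest of this section $\E$ denotes integration against $\mu_g$.

\begin{lemma}\label{lem-bridge}
{\bf (i)} If $P\ne P'$, then $\E\,b_{PP'}(\ell)\le c_g\,t^2\ell$.

{\bf (ii)} $\E\sum_Pb_{PP}(x)=o(gt)$ as $g\to\infty$.
\end{lemma}

\begin{proof}
(i) To move $P$ down by $t_1\le t$, slit the two segments of $\Gam_P$ from $P$ to depth $t_1$, and glue the left bank of each slit to the right bank of the other. Move $P'$ down by $t_2\le t$ in the same way, and call the result $X(t_1,t_2)$. This is the vertical rel flow, see \cite{EMZ,BSW}. It is defined and invertible on surfaces without vertical saddle connections. It preserves area and is a translation in period coordinates, so it preserves $\mu_g$.

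Let $n_\eps(X)$ count the saddle connections from $P$ to $P'$ with holonomy in $[0,\ell]\times[-\eps,\eps]$. Consider a bridge of length at most $\ell$ whose endpoints have depths $t_1$ and $t_2'$. For almost every such bridge, and for $t_2$ close to $t_2'$, the nearby segment with endpoints at depths $t_1$ and $t_2$ avoids the slits and the zeros. It is therefore a saddle connection from $P$ to $P'$ on $X(t_1,t_2)$, of vertical length $|t_2-t_2'|$. Hence
$$
b_{PP'}(\ell)\le\liminf_{\eps\to0}\frac1{2\eps}\int_0^t\int_0^tn_\eps(X(t_1,t_2))\,dt_1\,dt_2 .
$$
Now use Fatou's lemma and (b).

(ii) Since $b_{PP}(x)\le2t$, it suffices to show that for every $\delta>0$ the following event has probability $o(1)$: at least $\delta g$ zeros satisfy $b_{PP}(x)\ge\delta t$. By (i) and Markov's inequality,
$$
\sum_{P\ne P'}b_{PP'}(x)\le Mgt
$$
outside a set of measure $O(A/M)$. Suppose this bound and the event both hold.

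For each of these zeros choose a bridge from $P$ to $P$ of length at most $x$, with a uniformly distributed starting point. If it meets $\Gam_{P'}$, $P'\ne P$, then an initial part of it is a bridge from $P$ to $P'$. So the expected number of such pairs $(P,P')$ is at most $Mg/\delta$. By Tur\'an's theorem we can select $\delta'g$ zeros, with $\delta'=\delta'(\delta,M)>0$, for which the sets formed by $\Gam_P$ and its bridge are pairwise disjoint.

Each bridge closes up inside $\Gam_P$ to a $\sqrt A$-short curve with at most three corners and nonzero holonomy. By the Gauss--Bonnet formula, an annulus bounded by two such curves has at most two zeros in its interior. If a third curve lies in the annulus, so does its zero. Thus at most four of the curves belong to one homotopy class, and Lemma~\ref{lem-short} applies. Finally let $M\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-close}}
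Let $n(p)$ be the number of zeros $P$ such that the horizontal segment from $p$ to $u_xp$ meets $\Gam_P$. If $n(p)=0$, this segment sweeps out a flat rectangle of height $t$, and $p\in Z_{t,x}$. The points $p$ whose segment meets $\Gam_P$ have area between $x(2t-b_{PP}(x))$ and $2tx$. Hence $\int n\,d\mm\le A$, which gives $w_g(A)\ge1-A$. By Lemma~\ref{lem-bridge}(ii), moreover,
$$
\E\int n\,d\mm=A-o(1).
$$
A segment meeting both $\Gam_P$ and $\Gam_{P'}$ contains a bridge between them. The corresponding points $p$ have area at most $\int_0^x(b_{PP'}(\ell)+b_{P'P}(\ell))\,d\ell$. By Lemma~\ref{lem-bridge}(i),
$$
\E\int n(n-1)\,d\mm\le(2g-2)^2c_g\,t^2x^2=A^2+o(1).
$$
The Cauchy--Schwarz inequality now gives
$$
\E\,\mm\{n=0\}\le1-\frac{A^2}{A+A^2}+o(1)=\frac1{1+A}+o(1).
$$
If $\gam_p$ is closed and contractible, it lifts to a geodesic quadrilateral with four right angles in the universal cover, which is a CAT(0) space. By the flat quadrilateral theorem \cite[II.2.11]{BH}, the lift bounds a Euclidean rectangle, so $n(p)=0$. The remaining points of $Z_{t,x}$ are covered by Lemma~\ref{lem-loops}. \qed

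\section{Proof of Theorem~\ref{th-dim}}\label{sec-final}

Fix $\alpha\in(0,1)$ and $L\ge L_0$, and let
$$
\theta(\xi)=\min\{\max\{|\xi|,1\},L\}^\alpha .
$$
Then $\theta(\xi)\le1+|\xi|^\alpha$ and $1/\theta(L\xi)\le L^{-\alpha}(1+|\xi|^{-\alpha})$.

\begin{lemma}\label{lem-final}
There is $C_\alpha$, independent of $L$, such that for $g\ge g(\alpha,L)$ every probability measure $\tau$ satisfying (\ref{freq}) obeys
$$
\int\theta\,d\tau\le C_\alpha,\qquad\int\frac{d\tau(\xi)}{\theta(L\xi)}\le C_\alpha L^{-\alpha}.
$$
\end{lemma}

\begin{proof}
Take any sequence of such measures with $g\to\infty$. By Proposition~\ref{prop-close} they satisfy $|1-\widehat\tau(x)|\le\E_s\min\{1,|xs|\}+\sqrt{\kappa_g}$, so the sequence is tight. Both integrands are bounded and continuous, so it is enough to bound the integrals for a weak limit $\tau_\infty$. By Proposition~\ref{prop-close} and Fatou's lemma,
$$
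\E_s\max\{0,1-|xs|\}\le\widehat\tau_\infty(x)\le\E_s\frac1{1+|xs|}.
$$
The Fourier formulas for fractional moments give
\begin{align*}
\int|\xi|^\alpha\,d\tau_\infty&=c_\alpha\int_0^\infty\bigl(1-\widehat\tau_\infty(x)\bigr)\,x^{-1-\alpha}\,dx\le O_\alpha(1)\cdot\E_s|s|^\alpha,\\
\int|\xi|^{-\alpha}\,d\tau_\infty&=c_\alpha'\int_0^\infty\widehat\tau_\infty(x)\,x^{\alpha-1}\,dx\le O_\alpha(1)\cdot\E_s|s|^{-\alpha}.
\end{align*}
It remains to use (\ref{moments}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-dim}]
We may assume $\eps<1$. Take $\alpha=1-\eps/2$, and choose $L\ge L_0$ with $C_\alpha^2\le L^{\eps/2}$. Let $g\ge g(\alpha,L)$, let $X$ be as in Proposition~\ref{prop-freq}, and let $f\in L_0^2(X)$ be Lipschitz with $\|f\|=1$. By (\ref{uncert}) and the concavity of the logarithm,
$$
\frac1n\log\sig_f(J_n)\le\log\Bigl(\frac1n\sum_{j=1}^n\int\theta\,d\tau_{j-1}\Bigr)+\log\Bigl(\frac1n\sum_{j=1}^n\int\frac{d\tau_j(\xi)}{\theta(L\xi)}\Bigr).
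$$
Proposition~\ref{prop-freq} and Lemma~\ref{lem-final} show that almost surely
$$
\limsup_{n\to\infty}\frac1n\log\sig_f(J_n)\le\log(C_\alpha^2L^{-\alpha})\le-(1-\eps)\log L .
$$
By Lemma~\ref{lem-dim}, $\dim\sig_f\ge1-\eps$.

Consequently, if a Borel set $F$ has Hausdorff dimension less than $1-\eps$, the projection $\Pi(F)$ annihilates all Lipschitz functions of mean zero. These are dense in $L_0^2(X)$, so $\sig_f(F)=0$ for every $f\in L_0^2(X)$.
\end{proof}

\end{document}
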